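\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Lai}{{\rm La^{*}}}
\newcommand{\E}{\mathop{\rm E}\nolimits}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\newcommand{\noise}{\mathsf{N}_\rho}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\emptyset}{\varnothing}
\newcommand{\eps}{\varepsilon}
\newcommand{\tth}{\pi^*}
\newcommand{\lth}{\lambda^*}
\newcommand{\slth}{\Lambda^*}
\newcommand{\nchn}{\binom{n}{\lfloor n/2\rfloor}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{conjecture}{Conjecture}

\title{The middle levels are nearly optimal\\ for every forbidden induced subposet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
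\maketitle

\begin{abstract}
For a poset $P$, let $\Lai(n,P)$ be the largest size of a family of subsets of $\{1,\ldots,n\}$ with no induced copy of $P$, and let $e^*(P)$ be the largest number of consecutive levels of a Boolean lattice that never contain such a copy. The middle levels give $\Lai(n,P)\ge (e^*(P)-o(1))\nchn$. We prove that $\Lai(n,P)= O\big((e^*(P)+1)\log^{21}|P|\big)\nchn$ for every poset $P$ with at least two elements. This determines the Tur\'an threshold of every poset up to a polylogarithmic factor, and some factor of this kind is necessary. The same estimate holds for Lubell thresholds, and it yields the poset Ramsey numbers of $P$ to the same accuracy.
\end{abstract}

\section{Introduction}

The Erd\H{o}s--Stone theorem reads the Tur\'an density of a graph from a single parameter of that graph. We prove an approximate statement of this kind for set families that avoid a given poset.

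All posets in this article are finite and have at least two elements. Let $2^{[n]}$ be the inclusion order on the subsets of $[n]=\{1,\ldots,n\}$. A \emph{level} of $2^{[n]}$ consists of all sets of one size. A \emph{copy} of a poset $P$ is a system of sets $(S(x))_{x\in P}$ in which $S(x)\subseteq S(y)$ holds exactly when $x\le y$, so copies are always induced. A family $\F\subseteq 2^{[n]}$ with no copy of $P$ is \emph{$P$-free}, and $\Lai(n,P)$ is the largest size of such a family. Following Lu and Milans~\cite{LM}, we call $\tth(P)=\limsup_{n\to\infty}\Lai(n,P)/\nchn$ the \emph{Tur\'an threshold} of $P$.

Let $e^*(P)$ be the largest $k\ge 0$ such that every union of $k$ consecutive levels of every Boolean lattice is $P$-free. Taking the middle levels shows that $\tth(P)\ge e^*(P)$. Equality holds for chains, by the theorems of Sperner~\cite{Sperner} and Erd\H{o}s~\cite{Erdos}. Boehnlein and Jiang~\cite{BJ} proved equality whenever the Hasse diagram of $P$ is a tree.

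In the weak variant of the problem, a copy is allowed to have additional inclusions. Bukh~\cite{Bukh} and Griggs and Lu~\cite{GL} conjectured that the middle levels are then asymptotically optimal for every poset. Ellis, Ivan, and Leader~\cite{EIL} disproved this for $P=2^{[d]}$ with $d\ge 4$, and Tompkins~\cite{Tompkins} disproved it for $P=2^{[2]}$. Their examples also have $\tth(P)>e^*(P)$. In the weak variant the conjecture nevertheless holds up to a factor $O(\log|P|)$, because Gr\'osz, Methuku, and Tompkins~\cite{GMT} bounded the weak threshold of a poset of height $h$ by $O(h\log(|P|/h+2))$.

For induced copies, the known general bounds are much further apart. Lu and Milans~\cite{LM} showed that $\tth(P)=O(|P|)$ for posets of height $2$, and that this order is attained. They conjectured, as did Katona, that $\tth(P)$ is always finite. Methuku and P\'alv\"olgyi~\cite{MP} proved the conjecture with a bound that is typically exponential in $|P|$. Tomon~\cite{Tomon} obtained $\tth(P)\le |P|^{c_h}$ for posets of height $h$, where $c_h=2^{O(h\log h)}$, and raised the question of a linear bound.

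Our upper bounds concern the \emph{Lubell mass} $\ell(\F)=\sum_{A\in\F}1/\binom{n}{|A|}$, which is the expected number of members of $\F$ on a uniformly random maximal chain. As in~\cite{LM}, the \emph{strong Lubell threshold} $\slth(P)$ is the supremum of $\ell(\F)$ over all $n$ and all $P$-free $\F\subseteq 2^{[n]}$. The \emph{Lubell threshold} $\lth(P)$ is the corresponding limit superior as $n\to\infty$. M\'eroueh~\cite{Meroueh} proved that these are finite, again with an exponential bound. We show that every poset $P$ satisfies
\[
e^*(P)\;\le\;\tth(P)\;\le\;\lth(P)\;\le\;\slth(P)\;=\;O\big((e^*(P)+1)\log^{21}|P|\big).
\]
In other words, if an $r$-element poset appears in $k$ consecutive levels, then it appears in every family whose Lubell mass is at least a constant times $k\log^{21}r$. Since $e^*(P)\le |P|$, the bound is nearly linear in $|P|$ in the worst case, and it is often far smaller. All implied constants are absolute, and the exponents have not been optimized.

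The proof passes through the \emph{$2$-dimension} $\dim_2(P)$, the least $d$ such that $2^{[d]}$ contains a copy of $P$. Representing elements by their closed downsets gives $e^*(P)\le\dim_2(P)\le |P|$. The family $2^{[d-1]}$ with $d=\dim_2(P)$ gives $\slth(P)\ge\dim_2(P)$. We prove that $\slth(P)=O(\dim_2(P)\log^{19}|P|)$, and we expect that one logarithm is enough.

\begin{conjecture}
Every poset $P$ satisfies $\slth(P)=O(\dim_2(P)\log|P|)$.
\end{conjecture}

Whether $\tth(P)=O(|P|)$ always holds also remains open.

Section~\ref{sec:dim} bounds $\dim_2(P)$ in terms of $e^*(P)$. Section~\ref{sec:smooth} replaces a family by a smoother function that a random chain meets about equally often. Section~\ref{sec:spread} shows that this function hardly changes when a few well-spread elements are added to its argument. In Section~\ref{sec:embed}, we use these tools to bound $\slth(P)$ in terms of $\dim_2(P)$. Section~\ref{sec:general} contains the main theorem, its consequences, and posets with $e^*(P)=1$ and $\tth(P)=\Omega(\sqrt{\log|P|})$.

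\section{Consecutive Levels and the 2-Dimension}\label{sec:dim}

A copy of $P$ in a few levels may use a very large ground set. Our first lemma finds another copy on a small ground set. The proof uses the random partition of Calinescu, Karloff, and Rabani~\cite{CKR}, analyzed as in Mendel and Naor~\cite{MN}.

\begin{lemma}\label{lem:dim}
If $P$ is an $r$-element poset, then $\dim_2(P)=O\big((e^*(P)+1)\log^2 r\big)$.
\end{lemma}
\begin{proof}
Let $s=e^*(P)+1$, $k=\lceil\log_2 r\rceil$, and $p=1/(2ks)$. Fix a copy $(S(x))_{x\in P}$ in $s$ consecutive levels, and give $P$ the metric $|S(x)\triangle S(y)|$. Comparable elements are at distance less than $s$. We construct a random upset $U$ of $P$ such that
\begin{equation}\label{eq:sep}
\Pr[x\in U\mbox{ and }y\notin U]\ge p/32\qquad\mbox{whenever }x\not\le y.
\end{equation}
This suffices. Among $\lceil 64p^{-1}\ln r\rceil$ independent samples $U_1,U_2,\ldots$, a given pair fails to be separated with probability at most $r^{-2}$. For some outcome every pair is separated, and then the sets $\{i: x\in U_i\}$ form a copy of $P$.

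Choose $j\in[k]$ and a linear order of $P$ uniformly at random. The \emph{center} of $x$ is the first element within distance $(2j-1)s$ of $x$. Call $x$ \emph{interior} if all elements above $x$ have the same center as $x$. The interior elements form an upset.

Fix $x$, and let $B_i$ be the ball of radius $2is$ about $x$. If the first element of $B_j$ lies in $B_{j-1}$, then it is the center of every element within distance $s$ of $x$. Since $|B_0|=1$ and $|B_k|\le r$, the AM--GM inequality gives
\[
\Pr[x\mbox{ is interior}]\ge\frac1k\sum_{j=1}^k\frac{|B_{j-1}|}{|B_j|}\ge r^{-1/k}\ge\frac12 .
\]

Let $R$ contain each point of the ground set independently with probability $p$. Independently for each center $z$, choose one of the following four rules uniformly at random:
\begin{enumerate}
\item accept every element;
\item accept no element;
\item accept $x$ when $R$ meets $S(x)-S(z)$;
\item accept $x$ when $R$ misses $S(z)-S(x)$.
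\end{enumerate}
Let $U$ consist of the interior elements accepted by the rule of their center. Each rule is monotone, so $U$ is an upset.

Suppose that $x\not\le y$, and condition on a choice of centers for which $x$ is interior. If $x$ and $y$ have different centers, then the first two rules separate them with probability $1/16$. Otherwise, let $z$ be their common center and pick $i\in S(x)-S(y)$. If $i\notin S(z)$, then the third rule separates them when $R$ contains $i$ and misses $S(y)-S(z)$. If $i\in S(z)$, then the fourth rule does so when $R$ contains $i$ and misses $S(z)-S(x)$. In both cases the probability is at least $\frac14p(1-p)^{1/p-1}\ge p/16$, and \eqref{eq:sep} follows.
\end{proof}

\section{Smoothing along a Random Chain}\label{sec:smooth}

We generate chains by sampling with replacement. The \emph{random walk from $A$} is the sequence $A_t=A\cup\{w_1,\ldots,w_t\}$ for $t\ge 0$, where $w_1,w_2,\ldots$ are independent and uniform in $[n]$. Its transition operator is $(Tg)(A)=\frac1n\sum_{w\in[n]}g(A\cup\{w\})$.

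Fix $f\colon 2^{[n]}\to[0,1]$. We average $f$ over the near future of the walk, set aside the part above a threshold, and average the remainder over a longer time. Precisely, given a positive integer $m$, let $m_i=2^im$ and $f_0=f$, and for $i\ge0$ define
\[
g_i=\frac1{m_i}\sum_{j=m_i}^{2m_i-1}T^jf_i,\qquad f_{i+1}=\min\{g_i,4^{-i-1}\},\qquad h_i=g_i-f_{i+1}.
\]
The functions $f_i$, $g_i$, and $h_i$ take values in $[0,4^{-i}]$. Let
\[
\tilde f_m=\sum_{i\ge0}h_i\qquad\mbox{and}\qquad \hat f_m=\sum_{i\ge 0}2^{-i/2}g_i .
\]
The function $\tilde f_m$ is our substitute for $f$, and $\hat f_m$ will control its sensitivity. The errors below do not depend on the length of the walk, which matters when $f$ is sparse.

\begin{lemma}\label{lem:conc}
Let $0<\delta\le1$, $k\ge1$, and $b=400mk/\delta$. With probability at least $1-7e^{-k}$, the random walk from any given set satisfies
\[
\Big|\sum_{u<t}\tilde f_m(A_u)-F\Big|\le\delta F+b\qquad\mbox{and}\qquad\sum_{u<t}\hat f_m(A_u)\le 7(F+b)
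\]
for all $t$, where $F=\sum_{u<t}f(A_u)$.
\end{lemma}
\begin{proof}
Let $F_i$ and $G_i$ be the sums of $f_i(A_u)$ and $g_i(A_u)$ over $u<t$. Set $\delta_i=2^{-i/2}\delta/8$, $c_i=2^{1-i}m$, and $x_i=c_i(k+i)/\delta_i$.

Fix $i$. The function $v=m_i^{-1}\sum_{j=m_i}^{2m_i-1}\sum_{l=0}^{j-1}T^lf_i$ satisfies $0\le v\le c_i$ and $Tv-v=g_i-f_i$. With $\theta=\delta_i/c_i$, we have
\[
\frac{1+\theta Tv}{1+\theta v}=1+\frac{\theta(g_i-f_i)}{1+\theta v}\le\exp\Big(\theta g_i-\frac{\theta f_i}{1+\delta_i}\Big).
\]
Hence $(1+\theta v(A_t))\exp\big(\theta F_i/(1+\delta_i)-\theta G_i\big)$ is a nonnegative supermartingale with initial value at most $2$. It ever exceeds $e^{k+i}$ with probability at most $2e^{-k-i}$. Replacing $v$ by $c_i-v$ exchanges the roles of $f_i$ and $g_i$. Summing over $i$, we find that with probability at least $1-7e^{-k}$,
\[
F_i\le(1+\delta_i)(G_i+x_i)\qquad\mbox{and}\qquad G_i\le(1+\delta_i)(F_i+x_i)
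\]
hold for all $i$ and $t$. Assume that this event occurs.

Let $U_i=F_i+\sum_{j<i}\sum_{u<t}h_j(A_u)$. Then $U_0=F$, and $U_{i+1}$ is obtained from $U_i$ by replacing the term $F_i$ with $G_i$. We have $\prod_i(1+\delta_i)\le1+\delta$ and $\sum_ix_i\le b/2$. Therefore
\[
U_i\le(1+\delta)(F+b/2)\qquad\mbox{and}\qquad F\le(1+\delta)(U_i+b/2)
\]
for all $i$. Since $F_i\le4^{-i}t$, letting $i\to\infty$ proves the first inequality. The second follows from $G_i\le U_{i+1}$ and $\sum_i2^{-i/2}<7/2$.
\end{proof}

\section{Spread Perturbations}\label{sec:spread}

In this section, norms and inner products on $[n]^s$ refer to the uniform probability measure. For $I\subseteq[s]$ and $x\in[n]^I$, the function $g_{I\to x}$ is obtained from $g$ by fixing the coordinates in $I$ to be $x$. The \emph{noise operator} $\noise$ averages a function over the experiment in which each coordinate is independently kept with probability $\rho$ and otherwise resampled. It is self-adjoint and preserves nonnegativity.

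The next lemma is a crude form of the global hypercontractive inequality of Keevash, Lifshitz, Long, and Minzer~\cite{KLLM}, which was sharpened by Keller, Lifshitz, and Marcus~\cite{KLM}. The form that we need has a short proof.

\begin{lemma}\label{lem:hyper}
Let $q\ge2$, $0<\beta\le1$, and $\rho=\beta/(4q)$. Every function $g$ from $[n]^s$ to a Euclidean space satisfies
\[
\|\noise g\|_q^q\le\sum_{I\subseteq[s]}\beta^{q|I|}\,\E_{x\in[n]^I}\|g_{I\to x}\|_2^q .
\]
\end{lemma}
\begin{proof}
First let $s=1$. Put $c=\E g$ and $X=\beta(g-c)/2$, so that $\noise g=c+X/(2q)$. By Taylor's theorem,
\[
|\noise g|^q\le|c|^q+\tfrac12|c|^{q-2}\langle c,X\rangle+\tfrac18\big(|c|+|X|/(2q)\big)^{q-2}|X|^2 .
\]
The last term is at most $(|c|^{q-2}+|X|^{q-2})|X|^2$, and $\E X=0$. It follows that
\[
\|\noise g\|_q^q\le\big(|c|^2+\|X\|_2^2\big)^{q/2}+\|X\|_q^q\le\|g\|_2^q+\beta^q\|g\|_q^q .
\]

For $s>1$, apply the noise to the last $s-1$ coordinates, use this inequality in the first coordinate, and average over the others. Two terms result. To the first, apply induction with the vector-valued function $y\mapsto g(\cdot,y)$; this gives the summands with $1\notin I$. To the second, apply induction with each function $g(x,\cdot)$; this gives the summands with $1\in I$.
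\end{proof}

Let $a$ be a random point of $[n]^s$ and let $Z$ be a random subset of $[s]$, with any dependence between them. Write $a[Z]=\{a_i:i\in Z\}$. For $q\ge\max\{2,\log_2s\}$, we call $(a,Z)$ \emph{$(C,q)$-spread} if
\begin{enumerate}
\item $\Pr[a_I=x]\le(C/n)^{|I|}$ for all $I\subseteq[s]$ and $x\in[n]^I$,
\item $\Pr[a=x]\le e^{q/2}n^{-s}$ for all $x\in[n]^s$, and
\item $Z$ takes at most $e^{q/2}$ values.
\end{enumerate}
We show that $a[Z]$ can be hidden among the steps of a walk that is only a little longer than $s$. It is important that a single event $\EE$ serves for all functions and all starting sets.

\begin{lemma}\label{lem:hide}
Let $(a,Z)$ be $(C,q)$-spread and let $\rho=1/(8(C+1)q)$. There is an event $\EE$ of probability at least $9/10$ such that, for all $\psi\colon2^{[n]}\to\mathbb{R}$, all $A\subseteq[n]$, and all integers $M\ge s/\rho^2$,
\[
\E\Big[\one_\EE\,\big((T^{M-|Z|}\psi)(A\cup a[Z])-(T^M\psi)(A)\big)^2\Big]\le\frac{250s}{\rho^2M}\,\big(T^M(\psi^2)\big)(A).
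\]
\end{lemma}
\begin{proof}
For an outcome $\omega=(a,Z)$, let $\nu_\omega$ be the density on $[n]^s$ of a random point that agrees with $a$ on $Z$ and is uniform elsewhere. Let $\nu=\E_\omega\nu_\omega$ and $D=C+1$. Summing over the values of $Z$ gives $\nu\le e^q$. Summing over the values of $Z\cap I$ gives $\|\nu_{I\to x}\|_1\le D^{|I|}$.

We first show that $\|\noise\nu\|_2\le5$, in the manner of the level inequalities in~\cite{KLLM,KLM}. Among all functions $D^{-|I|}\nu_{I\to x}$, choose $g$ to maximize $R=\|\noise g\|_2$. Each restriction $(\noise g)_{J\to y}$ is an average of functions $\noise(g_{J\to y'})$, so its $2$-norm is at most $D^{|J|}R$. Lemma~\ref{lem:hyper} with $\beta=1/(2D)$ now gives $\|\noise\noise g\|_q^q\le(1+2^{-q})^sR^q\le eR^q$. By H\"older's inequality,
\[
R^2=\langle g,\noise\noise g\rangle\le\|g\|_1^{1-1/q}\|g\|_\infty^{1/q}\,e^{1/q}R\le e^{3/2}R .
\]
Thus $\|\noise\nu\|_2\le R\le5$.

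Let $v_\omega=\noise\nu_\omega$. The quantity $\langle v_\omega,\noise\nu\rangle$ is nonnegative and has mean at most $25$. Let $\EE$ be the event that it is at most $250$, so $\Pr[\EE]\ge9/10$. Given a function $u$ on $[n]^s$, put $c_\omega=\one_\EE\langle v_\omega,u\rangle$. Let $\omega'$ be an independent outcome. Since $\langle v_\omega,v_{\omega'}\rangle\ge0$ and $2c_\omega c_{\omega'}\le c_\omega^2+c_{\omega'}^2$, we have
\[
\|\E_\omega c_\omega v_\omega\|_2^2\le\E_{\omega,\omega'}\,c_\omega^2\langle v_\omega,v_{\omega'}\rangle\le250\,\E_\omega c_\omega^2 .
\]
Also $\E_\omega c_\omega^2=\langle\E_\omega c_\omega v_\omega,u\rangle$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:bessel}
\E\big[\one_\EE\langle v_\omega,u\rangle^2\big]\le250\|u\|_2^2 .
\end{equation}

Define $\Psi(x)=\psi(A\cup\{x_1,\ldots,x_M\})$ on $[n]^M$. Let $\Psi=\sum_{I\subseteq[M]}\Psi_I$ be its orthogonal (Hoeffding) decomposition; see~\cite[Section~8.3]{OD}. Here $\Psi_I$ depends only on the coordinates in $I$ and has mean zero in each of them, so $\noise\Psi_I=\rho^{|I|}\Psi_I$. Take
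\[
u=\sum_{\emptyset\ne I\subseteq[s]}\rho^{-|I|}\Psi_I .
\]
Then $\noise u=\E[\Psi\mid x_1,\ldots,x_s]-\E\Psi$. Hence $\langle v_\omega,u\rangle=\langle\nu_\omega,\noise u\rangle$ is the difference that is squared in the statement of the lemma. Because $\Psi$ is symmetric, $\|\Psi_I\|_2$ depends only on $|I|$. Using $\binom sj\le(s/M)^j\binom Mj$, we obtain
\[
\|u\|_2^2\le\sum_{j\ge1}\Big(\frac s{\rho^2M}\Big)^j\sum_{I\in\binom{[M]}{j}}\|\Psi_I\|_2^2\le\frac s{\rho^2M}\|\Psi\|_2^2 .
\]
The lemma follows from \eqref{eq:bessel}.
\end{proof}

\begin{lemma}\label{lem:stable}
In the setting of Lemma~\ref{lem:hide}, let $0<\delta\le1/64$ and $m\ge250s/(\rho\delta)^2$. For every $A\subseteq[n]$,
\[
\E\Big[\one_\EE\,\big|\tilde f_m(A\cup a[Z])-\tilde f_m(A)\big|\Big]\le5\delta\,\hat f_m(A).
\]
\end{lemma}
\begin{proof}
Fix $i$, and write $A'=A\cup a[Z]$, $\gamma=4^{-i}$, $\eta=2^{-i/2}\delta$, and $v=g_i(A)$. It is enough to show that $\E[\one_\EE|h_i(A')-h_i(A)|]\le5\eta v$. Recall that $h_i=\max\{g_i-\gamma/4,0\}$.

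Let $\psi=m_i^{-1}\sum_{j=0}^{m_i-1}T^jf_i$, so that $g_i=T^{m_i}\psi$ and $0\le\psi\le\gamma$. Let $u=(T^{m_i-|Z|}\psi)(A')$. Lemma~\ref{lem:hide} gives
\[
\E[\one_\EE(u-v)^2]\le\eta^2\gamma v .
\]
Moreover, $|T^{|Z|}\psi-\psi|\le s\gamma/m_i\le\eta^2\gamma$ everywhere, and so $|g_i(A')-u|\le\eta^2\gamma$.

If $v\ge\gamma/8$, then the expectation in question is at most $\eta\sqrt{\gamma v}+\eta^2\gamma\le5\eta v$. If $v<\gamma/8$, then $h_i(A)=0$, and $h_i(A')>0$ forces $u-v\ge\gamma/16$. The latter occurs together with $\EE$ with probability at most $256\eta^2v/\gamma$. As $h_i\le\gamma$, the expectation is at most $256\eta^2v\le5\eta v$.
\end{proof}

\section{Posets of Given 2-Dimension}\label{sec:embed}

To embed a subposet of $2^{[d]}$ in $\F$, we send the $d$ indices to random points of $[n]$ and add one common random walk to all the resulting sets. Each element of the poset waits until the elements below it are placed, and it is then placed at the next visit of its own walk to $\F$. Greedy embeddings along a common chain also appear in poset Ramsey theory~\cite{GMTR}. If the procedure fails, then one can avoid $\F$ altogether by switching from walk to walk along a chain of the poset. We rule this out by showing that the walks along any such chain split into few groups, within which the visit counts nearly agree.

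Let $\PP\subseteq2^{[d]}$ be a family that contains a maximal chain of $2^{[d]}$. Let $L$ be an integer, larger than a suitable absolute constant, with $|\PP|\le2^L$. In particular $d+1\le2^L$. Set
\begin{gather*}
\eps=\frac1{100L^3},\qquad\delta=\frac\eps{1500},\qquad C=1000(L+2),\qquad q=14L,\qquad\rho=\frac1{8(C+1)q},\\
m=\Big\lceil\frac{250}{(\rho\delta)^2}\Big\rceil,\qquad b=\frac{400mL^2}\delta,\qquad\mu=\frac{40b(d+1)}\eps .
\end{gather*}
Thus $m=O(L^{10})$, $b=O(L^{15})$, and $\mu=O(dL^{18})$.

Let $f\colon2^{[n]}\to[0,1]$ vanish on all sets of size greater than $n/2$, and let $\varphi=\sum_{t\ge0}T^tf$. We assume that the maximum value of $\varphi$ is $\mu$ and that it is attained at $A^*$. Starting from $A^*$ plays the role of the reduction to balanced families in~\cite{LM}. Choose $a_1,\ldots,a_d,w_1,w_2,\ldots$ independently and uniformly from $[n]$. For $Z\subseteq[d]$ and an interval $J$ of nonnegative integers, define
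\[
A_Z(t)=A^*\cup a[Z]\cup\{w_1,\ldots,w_t\}\qquad\mbox{and}\qquad H_Z(J)=\sum_{t\in J}f(A_Z(t)).
\]
Let $N$ be the first time at which $|A_\emptyset(t)|>n/2$. Then $N\ge1$, and $f(A_Z(t))=0$ for all $Z$ and all $t\ge N$.

For $Y\in\PP$ and an integer $0\le j<8^L$, let $\sigma_Y(j)$ be the first $t$ such that $H_Y([0,t))\ge j$ or $t=N$. A \emph{$Y$-window} is an interval $[\sigma_Y(j),\sigma_Y(j'))$, possibly empty. Call an outcome \emph{regular} if it has the following two properties.
\begin{itemize}
\item[(R1)] $H_Y([0,N))<8^L-1$ for all $Y\in\PP$.
\item[(R2)] Whenever $Y\in\PP$, $0\le j<8^L$, $s\in[d+1]$, and $Z$ either belongs to $\PP$ or is obtained from $Y$ by adding at most $L$ indices, the walk $(A_Z(\sigma_Y(j)+t))_{t\ge0}$ satisfies the inequalities of Lemma~\ref{lem:conc}, with $ms$ and $bs$ in place of $m$ and $b$.
\end{itemize}
Since $\E H_Y([0,N))\le\mu$, property (R1) fails with probability at most $2^L\mu/(8^L-1)$. Given $a$, each $\sigma_Y(j)$ is a stopping time. By Lemma~\ref{lem:conc} with $k=L^2$, property (R2) fails with probability at most $2^{L^2+5L+1}\cdot7e^{-L^2}$. As $L$ is large, the outcome is regular with probability at least $0.99$.

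Define $\dist_J(Z,Z')$ to be the maximum of $|H_Z(J')-H_{Z'}(J')|$ over all subintervals $J'$ of $J$. This satisfies the triangle inequality. We say that $Z$ and $Z'$ are \emph{$s$-far on $J$} if
\[
\dist_J(Z,Z')>\eps\max\{H_Z(J),H_{Z'}(J)\}+20bs .
\]
Let $Y\subseteq X$ be members of $\PP$, and let $s=|X-Y|+1$. A \emph{$K$-staircase for $(Y,X)$ on $J$} is a sequence $Z_0,\ldots,Z_K$ in $\PP$ such that $Y\subseteq Z_0\subseteq\cdots\subseteq Z_K\subseteq X$ and consecutive terms are $s$-far on $J$.

One added point can change the future of a walk completely, so short staircases do occur. The next lemma shows that long ones are exponentially unlikely. It is similar in spirit to H\aa stad's multi-switching lemma~\cite{Hastad}. The device of fixing a maximal popular pattern to obtain a spread distribution is standard; see~\cite{ALWZ,GLMWZ}.

\begin{lemma}\label{lem:stair}
Fix $Y\subseteq X$ in $\PP$, integers $0\le j,j'<8^L$, and $K\in[L]$. Let $W=[\sigma_Y(j),\sigma_Y(j'))$. The probability that the outcome is regular and there is a $K$-staircase for $(Y,X)$ on $W$ is at most $1000^{-K}$.
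\end{lemma}
\begin{proof}
Let $Q=X-Y$ and $s=|Q|+1$. Fix all $w_t$ and all $a_i$ with $i\notin Q$. This determines $W$ and leaves $a_Q$ uniform. Suppose that the event in the lemma now has probability greater than $1000^{-K}$, and condition on it. For each remaining outcome, select a staircase $Z_0,\ldots,Z_K$. Label each $i\in Q$ with the least $l$ such that $i\in Z_l$, or with $\infty$ if there is none.

A \emph{pattern} on $G\subseteq Q$ prescribes the value $a_i$ and the label of each $i\in G$. It is \emph{popular} if its probability is at least $(1000/n)^{|G|}$. The empty pattern is popular. Every pattern on $G$ has probability less than $1000^Kn^{-|G|}$, so a popular pattern has $|G|<K$. Choose a popular pattern with $|G|$ maximum, and condition on it as well.

By maximality, and since there are $K+2$ labels, $\Pr[a_I=x]\le(1000(K+2)/n)^{|I|}$ for all $I\subseteq Q-G$ and $x\in[n]^I$. Furthermore, each value of $a_{Q-G}$ has probability at most
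\[
1000^Kn^{-|Q|}(n/1000)^{|G|}\le e^{q/2}n^{-|Q-G|}.
\]

Since $|G|<K$, some $l\in[K]$ is not used as a label on $G$. Then $Z_{l-1}\cap G=Z_l\cap G$, and this set is determined by the pattern. Let $B$ be its union with $Y$. The walk $A_B(t)$ is no longer random, and we compare the walks of $Z_{l-1}$ and $Z_l$ with it.

Let $Z$ be either $Z_{l-1}$ or $Z_l$. The set $Z-B$ lies in $Q-G$ and takes at most $2^L$ values. After extending $a_{Q-G}$ to length $s$ by independent uniform coordinates, the pair $(a_{Q-G},Z-B)$ is $(C,q)$-spread. Apply Lemma~\ref{lem:stable} with $A=A_B(t)$ and sum over $t\in W$. By Markov's inequality,
\begin{equation}\label{eq:close}
\sum_{t\in W}\big|\tilde f_{ms}(A_Z(t))-\tilde f_{ms}(A_B(t))\big|\le50\delta\sum_{t\in W}\hat f_{ms}(A_B(t))
\end{equation}
with probability at least $8/10$. Hence some outcome satisfies \eqref{eq:close} for both choices of $Z$.

This outcome is regular. Let $\Delta=\dist_W(Z,B)$. Each subinterval of $W$ is a difference of two initial segments of $W$, so (R2) and \eqref{eq:close} give
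\[
\Delta\le350\delta\big(H_B(W)+bs\big)+2\big(\delta H_B(W)+bs\big)+2\big(\delta H_Z(W)+bs\big).
\]
Substituting $H_B(W)\le H_Z(W)+\Delta$ and using $352\delta\le1/2$, we get $\Delta\le708\delta H_Z(W)+10bs$. Since $1416\delta\le\eps$, the triangle inequality shows that $Z_{l-1}$ and $Z_l$ are not $s$-far on $W$. This contradicts the choice of the staircase.
\end{proof}

\begin{lemma}\label{lem:block}
With probability at least $1/10$, the following holds. For every maximal chain $Z_0\subset\cdots\subset Z_d$ of $2^{[d]}$ that lies in $\PP$, and all integers $0=t_0\le t_1\le\cdots\le t_{d+1}=N$, there is an index $i$ with $H_{Z_i}([t_i,t_{i+1}))>0$.
\end{lemma}
\begin{proof}
Let $M_0=H_\emptyset([0,N))$. We have $\E M_0=\mu$ and $\E M_0^2\le2\E\sum_tf(A_\emptyset(t))\varphi(A_\emptyset(t))\le2\mu^2$. By the Paley--Zygmund inequality, $M_0\ge\mu/2$ with probability at least $1/8$. There are at most $256^L$ choices of $(Y,X,j,j')$ in Lemma~\ref{lem:stair}, and $[0,N)=[\sigma_\emptyset(0),\sigma_\emptyset(8^L-1))$ in a regular outcome. Therefore, with probability at least $1/8-0.01-0.001-0.256^L\ge1/10$, the outcome is regular and
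\begin{itemize}
\item[(a)] $20b(d+1)\le\eps M_0$,
\item[(b)] there is no $1$-staircase for $(\emptyset,[d])$ on $[0,N)$, and
\item[(c)] no pair $(Y,X)$ has an $L$-staircase on a $Y$-window.
\end{itemize}
Fix such an outcome, and suppose that $H_{Z_i}([t_i,t_{i+1}))=0$ for all $i$.

A \emph{block} is a segment $Z_i,\ldots,Z_{i'}$ of the chain together with an interval $J\subseteq[t_i,t_{i'+1})$. Its \emph{size} is $s=i'-i+1$, its \emph{mass} is $M=H_{Z_i}(J)$, and its \emph{diameter} $D$ is the largest value of $\dist_J$ between two of its sets. A block of size $1$ has mass $0$. We start with the whole chain and the interval $[0,N)$, and we subdivide while nearly preserving the total mass.

Consider a block with $J=[t,t')$, and let $Y=Z_i$. Put $j=\lfloor H_Y([0,t))\rfloor+1$ and $j'=\lfloor H_Y([0,t'))\rfloor$; both are less than $8^L$ by (R1). Since $f\le1$, the window $W=[\sigma_Y(j),\sigma_Y(j'))$ lies in $J$ and satisfies $M-3\le H_Y(W)\le M$. Read the segment in order, and begin a new run whenever the current set is $s$-far on $W$ from the first set of the current run. By (c), there are at most $L$ runs. Cut the segment at its midpoint as well. Give each resulting piece $Z_l,\ldots,Z_{l'}$ the interval $W\cap[t_l,t_{l'+1})$.

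We obtain at most $2L$ new blocks of size at most $\lceil s/2\rceil$, and their intervals partition $W$. Their total mass differs from $M$ by at most $2LD+3$. Every set $Z$ of the old block has $H_Z(W)\le M+D$, so each new block has diameter at most $2(\eps(M+D)+20bs)$.

Let $M_h$ and $D_h$ be the total mass and the total diameter after all blocks have been subdivided $h$ times. The sizes always sum to $d+1$. Using (a), we obtain
\[
|M_{h+1}-M_h|\le2LD_h+3\eps M_0\qquad\mbox{and}\qquad D_{h+1}\le4L\eps(M_h+D_h+M_0).
\]
By (a) and (b), the distance $\Delta=\dist_{[0,N)}(\emptyset,Z_i)$ satisfies $\Delta\le\eps(M_0+\Delta)+\eps M_0$ for each $i$. Hence $D_0\le8\eps M_0$. Induction now gives
\[
D_h\le16L\eps M_0\qquad\mbox{and}\qquad|M_h-M_0|\le35hL^2\eps M_0\qquad\mbox{for }0\le h\le L.
\]
In particular, $M_L\ge0.65M_0>0$. But $d+1\le2^L$, so all blocks have size $1$ after $L$ rounds, and $M_L=0$.
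\end{proof}

It remains to carry out the greedy embedding.

\begin{theorem}\label{thm:dim}
If $P$ is an $r$-element poset, then $\dim_2(P)\le\slth(P)=O(\dim_2(P)\log^{19}r)$.
\end{theorem}
\begin{proof}
The lower bound was noted in the introduction. For the upper bound, take a copy of $P$ on $\dim_2(P)$ points and replace each point by a \emph{group} of $c=\lceil\log_{4/3}(20r)\rceil$ indices. This gives a copy $(S(x))_{x\in P}$ in $2^{[d]}$, where $d=c\dim_2(P)$.

Let $\PP$ consist of the sets $S\cup(S'\cap[j])$, where $0\le j\le d$ and each of $S$ and $S'$ is $\emptyset$, $[d]$, or a set of the copy. Every chain of the copy extends within $\PP$ to a maximal chain of $2^{[d]}$. Since $|\PP|\le(r+2)^2(d+1)$, we may choose $L=O(\log r)$ depending only on $r$. Then $\mu=O(\dim_2(P)\log^{19}r)$. We show that every $\F\subseteq2^{[n]}$ with $\ell(\F)\ge2\mu$ contains a copy of $P$. Note that $n\ge4d$, because $\ell(\F)\le n+1$.

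Taking complements replaces $P$ by its dual, which has the same size and $2$-dimension. So we may assume that all members of $\F$ have size at most $n/2$ and that $\ell(\F)\ge\mu$. The sets visited by the random walk from $\emptyset$ form a uniformly random maximal chain, and hence $\sum_t(T^t\one_\F)(\emptyset)\ge\mu$. Multiplying $\one_\F$ by a suitable constant in $(0,1]$, we obtain a function $f$ with $\max\varphi=\mu$. We run the experiment above with this $f$.

Call $i\in[d]$ \emph{private} if $a_i\notin A_\emptyset(N-1)$ and $a_i\ne a_j$ for every $j$ outside the group of $i$. Given the walk and the other groups, the indices of one group fail to be private independently, each with probability at most $1/2+d/n\le3/4$. So some group lacks a private index with probability at most $r(3/4)^c\le1/20$. Fix an outcome in which every group has a private index and the conclusion of Lemma~\ref{lem:block} holds.

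Process $P$ in the order of a linear extension. Let $t^-(x)=\max\{t(y):y<x\}$, with $t^-(x)=0$ when $x$ is minimal. Let $t(x)$ be the least $t\ge t^-(x)$ such that $A_{S(x)}(t)\in\F$. When it exists, $t(x)<N$.

Suppose that $x$ is the first element for which $t(x)$ does not exist. Tracing the maxima backwards, we find a chain $x_1<\cdots<x_h=x$ with $t^-(x_1)=0$ and $t^-(x_{i+1})=t(x_i)$. The intervals $[t^-(x_i),t(x_i))$ for $i<h$ and the interval $[t^-(x_h),N)$ partition $[0,N)$. On the $i$th of them, the walk $A_{S(x_i)}$ avoids $\F$. Extend $S(x_1),\ldots,S(x_h)$ to a maximal chain in $\PP$, and assign empty intervals to the added sets. This contradicts the conclusion of Lemma~\ref{lem:block}.

Thus $X_x=A_{S(x)}(t(x))$ is a member of $\F$ for every $x\in P$. If $x\le y$, then $X_x\subseteq X_y$. If $x\not\le y$, then $S(x)-S(y)$ contains a whole group, and a private index $i$ of this group gives $a_i\in X_x-X_y$. So $(X_x)_{x\in P}$ is a copy of $P$ in $\F$.
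\end{proof}

The exponent $19$ cannot be lowered below $1/2$. Gajdzica, Hodor, and Micek~\cite{GHM} partitioned a Boolean lattice of dimension $\Omega((d/\log d)^{3/2})$ into two $2^{[d]}$-free families. This gives $\slth(2^{[d]})\ge d^{3/2-o(1)}$, whereas $2^{[d]}$ has $2$-dimension $d$ and has $2^d$ elements.

\section{Lubell and Tur\'an Thresholds of General Posets}\label{sec:general}

We now combine the two bounds.

\begin{theorem}\label{thm:main}
If $P$ is an $r$-element poset, then
\[
e^*(P)\le\tth(P)\le\lth(P)\le\slth(P)=O\big((e^*(P)+1)\log^{21}r\big).
\]
Moreover, $\Lai(n,P)=O\big((e^*(P)+1)\log^{21}r\big)\nchn$ uniformly in $n$.
\end{theorem}
\begin{proof}
The $e^*(P)$ middle levels give the first inequality. The bound on $\slth(P)$ follows from Lemma~\ref{lem:dim} and Theorem~\ref{thm:dim}. The remaining statements follow from the definitions and the inequality $|\F|\le\ell(\F)\nchn$.
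\end{proof}

For many posets this is far below any bound that is linear in $|P|$. By Birkhoff's representation theorem, a distributive lattice whose longest chain has $h$ elements has a copy in $2^{[h-1]}$. Theorem~\ref{thm:dim} therefore gives the following.

\begin{cor}
If $P$ is a distributive lattice of height $h$, then $h-1\le\tth(P)=O(h\log^{19}|P|)$.
\end{cor}

For instance, when $D$ is fixed, the grid $[k]^D$ has $k^D$ elements and Tur\'an threshold $k^{1+o(1)}$.

The \emph{poset Ramsey number} $R_k(P)$ of Axenovich and Walzer~\cite{AW} is the least $n$ such that every $k$-coloring of $2^{[n]}$ has a monochromatic copy of $P$.

\begin{cor}
For every poset $P$ and every $k\ge1$, we have $k\,e^*(P)\le R_k(P)=O\big(k(e^*(P)+1)\log^{21}|P|\big)$.
\end{cor}
\begin{proof}
If $n+1\le k\,e^*(P)$, then we may give each color at most $e^*(P)$ consecutive levels. On the other hand, every $k$-coloring has a color class of Lubell mass at least $(n+1)/k$, and Theorem~\ref{thm:main} applies to this class.
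\end{proof}

Finally, we show that the logarithmic factor in Theorem~\ref{thm:main} cannot be dropped, even for the Tur\'an threshold. The construction labels the ground set by vectors and keeps the independent sets, an idea of Ellis, Ivan, and Leader~\cite{EIL}.

\begin{prop}
Let $P_R$ be the inclusion order on the subsets of $[R]$ of sizes $1$ and $2$, where $R\ge2$. Then $e^*(P_R)=1$ and $\tth(P_R)=\Omega(\sqrt{\log|P_R|})$.
\end{prop}
\begin{proof}
Two levels contain $P_R$ and one level does not, so $e^*(P_R)=1$. Let $m$ be a positive integer with $R>(2m)!\,8^{2m^2}$. It suffices to show that $\tth(P_R)\ge m-1$.

Let $k=\lfloor n/2\rfloor$, and label the points of $[n]$ with independent uniform vectors in $\mathbb{F}_2^k$. Let $\F$ consist of the sets of sizes $k-m,\ldots,k-1$ whose labels are linearly independent. A set of size $k-j$ is dependent with probability less than $2^{-j}$. Hence some labeling gives $|\F|\ge(m-1-o(1))\nchn$.

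Suppose that $\F$ contains a copy of $P_R$ with minimal sets $X_i$ and maximal sets $X_{ij}$. The sets $X_i\triangle X_1$ are distinct. They have size at most $2m$, since $X_1\cup X_i\subseteq X_{1i}$ for $i\ne1$. By the Erd\H{o}s--Rado theorem~\cite{ER}, some $8^m+1$ of them form a sunflower, that is, they have a common pairwise intersection $Y$. We consider only the corresponding indices.

Let $B=X_1\triangle Y$, so that $|B|\ge k-3m$. The sets $X_i\triangle B$ are pairwise disjoint, and therefore $B\subseteq X_i\cup X_j\subseteq X_{ij}$ for $i\ne j$. Because the copy is induced, no $X_l$ is contained in $B$. Choose $x_l\in X_l-B$ for each $l$; these points are distinct. The labels of $B$ span a subspace with at most $8^m$ cosets, so two points $x_i$ and $x_j$ have labels in the same coset. Now $B\cup\{x_i,x_j\}$ is a dependent subset of $X_{ij}$, a contradiction.
\end{proof}

The infimum of the exponents of $\log r$ for which Theorem~\ref{thm:main} holds therefore lies between $1/2$ and $21$.

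\end{document}
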